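\documentclass{amsart}
\usepackage{amssymb,amsmath}
\title[Invariant probabilities for typical tangent maps]{Absolutely
continuous invariant probabilities for typical tangent maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand\ccc{\mathbb{C}}
\newcommand\cbar{\overline{\mathbb{C}}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dist{\operatorname{dist}}
\newcommand\area{\operatorname{area}}
\newcommand\G{\mathcal{G}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\begin{abstract}
We show that Lebesgue almost every map $z\mapsto\lambda\tan z$,
$\lambda\in\ccc$, is hyperbolic, or preserves an ergodic probability
equivalent to Lebesgue measure, or has derivatives at most
$\exp(C\log^3n)$ along the singular orbit. That orbit may be recurrent
and unbounded.
\end{abstract}
\maketitle

Invariant densities for transcendental maps have mostly been studied
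one map at a time, under strong assumptions on the singular orbits.
Here we ask what happens for a typical parameter, and prove the
following.

\begin{thm}\label{main}
For Lebesgue almost every $\lambda\in\ccc$, the map
$f(z)=\lambda\tan z$ and its asymptotic value $v=i\lambda$ satisfy
exactly one of the following, with $c,C>0$ depending on $\lambda$.
\begin{itemize}
\item[(a)] $f$ is hyperbolic, that is, $v$ tends to an attracting cycle.
\item[(b)] The Julia set is $\cbar$, and $f$ preserves an ergodic
probability measure equivalent to Lebesgue measure. Moreover
$\max_{j\le n}|(f^j)'(v)|\ge\exp(cn^{5/6})$ for large $n$.
\item[(c)] $f$ is not hyperbolic and $|(f^n)'(v)|\le\exp(C\log^3n)$
for all $n\ge2$.
\end{itemize}
\end{thm}

Thus almost every tangent map whose derivative at $v$ exceeds
$\exp(\log^4n)$ along some subsequence, however sparse, is stochastic.
This includes almost every map with positive upper Lyapunov exponent
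at $v$. Lyubich \cite{Lyu} proved that almost every real quadratic map
is regular or stochastic. Theorem~\ref{main} gives that dichotomy for
the complex tangent family outside the class (c). We expect (c) to
have measure zero, but we do not prove this. It is where infinitely
renormalizable maps, like those of \cite{CJK1}, should lie. At the end
we check that (b) has positive measure.

Our starting point is the theorem of Dobbs and Skorulski \cite{DS},
and of Kotus and \'Swi\c{a}tek \cite{KS1}, that exponential maps with
bounded singular orbit have no finite invariant density. For
meromorphic maps such densities can exist, see \cite{KS2,MU,Dob1}.
Those papers assume that the singular values are not recurrent. In
parameter space, Dobbs \cite{Dob2} showed that Misiurewicz exponential
maps are density points of hyperbolicity. For interval maps, Gao and
Shen \cite{GS} showed that summability almost surely implies the
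Collet--Eckmann condition. Summability controls the derivative at all
times and yields transversality. We have neither at the outset.

Transversality will come from the contraction of quadratic
differentials, an idea of Thurston used in \cite{Lev,HSS} and, for
tangent maps, in \cite{CJK1,CJK2}. The main new tool,
Lemma~\ref{loss}, makes the contraction effective, with constants
polynomial in the number of poles. Lemma~\ref{mane} is an expansion
estimate with similar constants. With these, a single time of large
derivative produces either a better such time or a definite proportion
of hyperbolic parameters nearby. At a density point of non-hyperbolic
parameters this forces slow recurrence. A parameter exclusion, in the
spirit of \cite{AM,GS}, then gives enough growth for an invariant
density. Density points and large derivatives are combined in a
related way for polynomials in \cite{ALS}.

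After a linear conjugacy and a rescaling of the parameter we may take
\[
f(z)=f_\lambda(z)=\lambda\tanh(z/2).
\]
This is an odd universal covering
$\ccc\to\cbar\setminus\{\pm\lambda\}$ of period $2\pi i$, with
\[
f'=(\lambda^2-f^2)/2\lambda,\qquad f''/f'=-f/\lambda,\qquad f/f'=\sinh .
\]
We keep $\lambda$ in an open set with compact closure in
$\ccc\setminus\{0\}$. Unless we say otherwise, the constants $c,C$ and
those implied by $\lesssim$ and $\asymp$ depend only on this set. Both
$|f'(z)|$ and $\dist(f(z),\pm\lambda)$ are $\gtrsim e^{-|\re z|}$, and
they are $\asymp e^{-|\re z|}$ if $|\re z|\ge1$. If $|f(z)|$ is large,
the distance from $z$ to the nearest pole is $\asymp1/|f(z)|$.

Write $x_j=f^j(x)$ and $D_j(x)=(f^j)'(x)$. For the singular orbit write
$z_j=f^j(\lambda)$, $D_j=D_j(\lambda)$ and
\[
K_n=\max_{j\le n}|\re z_j|,\qquad M_n=2+\max_{j\le n}|z_j|,\qquad
s_n=\max_{j\le n}\log|D_j|.
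\]
Call $\lambda$ \emph{typical} if it is a Lebesgue density point of the
closed set of non-hyperbolic parameters and no $z_j$ is $\infty$. The
last condition removes only a countable set, so almost every
non-hyperbolic parameter is typical.

A simply connected domain $W\ni x_j$ \emph{pulls back} if there is a
univalent $\psi:W\to\ccc$ with $f^j\circ\psi=\mathrm{id}$ and
$\psi(x_j)=x$. This holds if $W$ omits $\pm z_0,\dots,\pm z_{j-1}$.
For $i<j$, the map $f$ is injective on the image of
$\psi_i=f^i\circ\psi$, which therefore contains no disc of radius
greater than $\pi$. By Koebe's theorem,
\begin{equation}\label{bloch}
|\psi_i'|\lesssim\text{the hyperbolic density of }W\qquad(i<j).
\end{equation}
If $f$ is not hyperbolic, then for $r\lesssim1$,
\begin{equation}\label{trap}
f^j(B(\lambda,r))\subset B(z_j,C)\quad\Longrightarrow\quad
e^{|\re z_j|}\lesssim1/r .
\end{equation}
Otherwise one of $\pm f^{j+1}$ would map $B(\lambda,r)$ compactly into
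itself.

\begin{lem}\label{dist}
Suppose that
\[
\delta:=|x'-x|+|\lambda'-\lambda|\sum_{i\le j}|D_i(x)|^{-1}
\le c\Big(\sum_{i\le j}|D_i(x)|\Big)^{-1}.
\]
Then $|f_{\lambda'}^i(x')-x_i|\lesssim\delta|D_i(x)|$ and
$|(f_{\lambda'}^i)'(x')/D_i(x)-1|\le1/2$ for $i\le j$.
\end{lem}
\begin{proof}
We have $|f''/f'|\lesssim1+|f'(z)|$ within distance $c/(1+|f'(z)|)$ of
$z$. Changing the parameter moves $f(z)$ by
$O(|\lambda'-\lambda|(1+|f'(z)|))$ and multiplies $f'$ by
$\lambda'/\lambda$. Both claims follow by induction on $i$, since the
accumulated distortion is
$\lesssim\delta\sum|D_i(x)|+j|\lambda'-\lambda|\lesssim c$.
\end{proof}

Below, $\|q\|=\int_\ccc|q|$, the integral being with respect to area.

\begin{lem}\label{loss}
Let $q=O(z^{-3})$ be a rational function with at most $n$ poles, all
simple and in $\{|\re z|\le K\}$. Put $p(z)=\sum_kq(z+2\pi ik)$ and
$a=\lim_{\re z\to+\infty}e^zp(z)$. Then
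\[
\|q\|-\int_{\ccc/2\pi i\mathbb Z}|p|\ \gtrsim\ n^{-14}e^{-K}|a| .
\]
\end{lem}
\begin{proof}
Assume $a\neq0$, and let $\zeta=e^{-z}$. If $q$ has residues $c_w$ at
its poles $w$, then
\[
p=\sum_w\frac{c_w}{1-\zeta e^w}
 =a\zeta\,\frac{\prod_i(1-\zeta/\alpha_i)}{\prod_w(1-\zeta e^w)},
\]
with fewer than $n$ numbers $\alpha_i$. On $|\zeta|=t$, the upper
product is at least $|P(t)|$ in modulus, where
$P(t)=\prod(1-t/|\alpha_i|)$. Let $r=e^{-K}/n$. Markov's inequality on
$[0,r]$ says that $\max|P'|\le2n^2r^{-1}\max|P|$. As $P(0)=1$, we get
$|P|\ge1/2$ on a subinterval of length $r/4n^2$. Its right half gives
a vertical strip of width $\gtrsim n^{-2}$ on which
$|p|\gtrsim n^{-3}e^{-K}|a|$. Choose a substrip $\Sigma$ of width
$\asymp n^{-3}$ without zeros of $q$, and write $q/p=g^2$ on $\Sigma$.

The translates of $q/p$ sum to $1$, so
\[
\|q\|-\int_{\ccc/2\pi i\mathbb Z}|p|
=\int_\ccc|p|\Big(\Big|\frac qp\Big|-\re\frac qp\Big)
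\gtrsim n^{-3}e^{-K}|a|E,\qquad E:=\int_\Sigma(\im g)^2 .
\]
Cut the central line of $\Sigma$ into segments $I_k$ of length $2\pi$.
Let $b_k=\sup_{I_k}(\im g)^2+\int_{I_k}|g'|^2$. Interior estimates for
the harmonic function $\im g$ give $\sum b_k\lesssim n^9E$.

By the argument principle in $\zeta$, $\arg p$ changes by at least
$2\pi$ along each $I_k$. The total variation of $\arg q$ on the whole
line is at most $2\pi n$. So, with at most $2n$ exceptions, $\arg g$
changes by more than $\pi/2$ along $I_k$. Then $|g|\le\sqrt2|\im g|$
somewhere on $I_k$, and $\sup_{I_k}|g|^2\lesssim b_k$. An exceptional
segment is within $2n$ segments of an ordinary one, so
$|g|^2\lesssim n\sum b_k$ on it, by Cauchy--Schwarz. Hence
$1\le\sum_k\sup_{I_k}|g|^2\lesssim n^{11}E$.
\end{proof}

Set $u_j=dz_j/d\lambda$, $\ell(z)=(1+|z|)\log(2+|z|)$ and
\[
\eta_n=n^{15}(K_{n-1}+\log M_{n-1})\,e^{K_{n-1}}\,\ell(z_n)/|D_n| .
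\]

\begin{lem}\label{trans}
If $\eta_n\le c$, then $|u_n|\gtrsim\ell(z_n)/\eta_n$. If also
$B(z_n,r)$ pulls back, where $r\le1+|z_n|$, then
\[
|u_k|\lesssim|u_n|/r\quad(k<n),\qquad
\Big|\frac d{d\lambda}\log D_k\Big|\lesssim|u_n|/r\quad(k\le n).
\]
\end{lem}
\begin{proof}
Let $K=K_{n-1}$ and $\Lambda=K+\log M_{n-1}$. We have $u_k=D_kT-R_k$,
where
\[
T=\frac{u_n}{D_n}=\sum_{j=0}^n\frac{z_j}{\lambda D_j},\qquad
R_k=D_k\sum_{j=k+1}^n\frac{z_j}{\lambda D_j}.
\]
Put $\gamma_w(z)=2w/(z^2-w^2)$ and
\[
\phi_w(z)=\gamma_w(z)-\frac w\lambda\gamma_\lambda(z)
=\frac{2w(w^2-\lambda^2)}{(z^2-w^2)(z^2-\lambda^2)},\qquad
\gamma_w^*=\frac{\phi_{f(w)}}{f'(w)}.
\]
Comparing poles and limits as $\re z\to\pm\infty$ shows that
\[
\sum_k\gamma_w(z+2\pi ik)=\frac{\sinh w}{\cosh z-\cosh w}
=\gamma_w^*(f(z))f'(z)^2 .
\]
Direct integration gives
\[
\|\phi_w\|\lesssim\ell(w),\qquad
\|\gamma_w^*\|\lesssim E(w):=\frac{|\re w|+\log(2+|f(w)|)}{1+|f(w)|}.
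\]

Fix $k<n$ and $(\alpha,\beta)\ne(0,0)$ with $\alpha T+\beta R_k=0$.
Let $c_j=\alpha/D_j$ for $j\le k$ and $c_j=(\alpha+\beta D_k)/D_j$ for
$j>k$, so that $\sum_{j\le n}c_jz_j=0$. Apply Lemma~\ref{loss} to
\[
q=\sum_{j<n}c_j\phi_{z_j}
 =\sum_{j<n}c_j\gamma_{z_j}+\frac{c_nz_n}\lambda\gamma_\lambda .
\]
We find $p=(q^*\circ f)(f')^2$, so $\int|p|=\|q^*\|$, with
\[
q^*=q+c_n\phi_{z_n}-\beta\gamma^*_{z_k}
+\frac{c_nz_n}\lambda\gamma_\lambda^*,\qquad
\frac a2=-\alpha\lambda-\beta\sinh z_k+\frac{c_nz_n}\lambda\sinh\lambda .
\]
As $|\sinh z_k|\lesssim e^KE(z_k)$, it follows that
\[
|\alpha|\lesssim n^{14}e^K\big(|\beta|E(z_k)
+(|\alpha|+|\beta D_k|)\,\ell(z_n)/|D_n|\big).
\]
For small $\eta_n$ the term in $\alpha$ on the right is absorbed. Thus
$\beta\ne0$ and
\begin{equation}\label{drift}
|R_k|\lesssim n^{14}e^K|T|\big(E(z_k)+|D_k|\ell(z_n)/|D_n|\big).
\end{equation}
Since $1=T-R_0$, we get
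$n\lesssim n^{15}\Lambda e^K|T|=\eta_n|u_n|/\ell(z_n)$. This proves
the first claim.

The image of $B(z_n,r)$ under $\psi_k$ contains no pole. With
\eqref{bloch}, this gives $(1+|z_{k+1}|)|D_k|\lesssim|D_n|/r$. Also
$(1+|z_{k+1}|)E(z_k)\lesssim\Lambda\ell(z_n)/r$. So \eqref{drift}
yields $(1+|z_{k+1}|)|R_k|\lesssim|u_n|/(nr)$, and the bound for $u_k$
follows. Finally,
\[
\frac d{d\lambda}\log D_k
=u_n\Big(\frac{\psi_k''}{\psi_k'}-\frac{\psi_0''}{\psi_0'}\Big)(z_n)
+\sum_{j<k}\frac{1+z_{j+1}R_j}\lambda ,
\]
and the bracket is $O(1/r)$ by univalence.
\end{proof}

Given $m$, $b\ge1$ and $0<\rho\le|z_m|$, take the horizontal segment
of length $(b+2)\rho$ which starts at $z_m$ and points away from the
imaginary axis. Let $\Omega$ be its $\rho/10$-neighbourhood. Tildes
will refer to a second parameter $\tilde\lambda$.

\begin{lem}\label{porous}
Fix $b$ and a typical $\lambda$. Consider a sequence of pairs
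$(m,\rho)$ with $\eta_m\to0$ and $\rho\to\infty$. Suppose that for
each $V$, and all sufficiently late pairs, $B(\tilde z_m,\rho/4)$
pulls back whenever $\tilde z_m\in\Omega$ and
\begin{equation}\label{near}
|\tilde z_j-z_j|\le V\quad(j<m),\qquad
\big|\log|\tilde D_j/D_j|\big|\le V\quad(j\le m).
\end{equation}
Then $\log|D_m|\ge|\re z_m|+b\rho$ for all sufficiently late pairs.
\end{lem}
\begin{proof}
Continue the local inverse $w\mapsto\tilde\lambda(w)$ of
$\tilde\lambda\mapsto\tilde z_m$ along segments from $z_m$ in
$\Omega$. While \eqref{near} holds, $\tilde\eta_m\le C(b,V)\eta_m$.
By Lemma~\ref{trans}, $d\tilde\lambda/dw=o(1/\rho)$, and the
$w$-derivatives of $\tilde z_j$ and $\log\tilde D_j$ in \eqref{near}
are at most $C/\rho$. So with $V$ a large multiple of $b$,
\eqref{near} never fails. The inverse is therefore univalent on
$\Omega$, and the diameter of its image tends to zero.

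Suppose the conclusion fails infinitely often. Every $w$ within
$\rho/20$ of the far end of the segment then has
$|\re w|\ge\log|\tilde D_m|+\rho$. The $m$th iterate maps
$B(\tilde\lambda,c/|\tilde D_m|)$ into $B(w,1)$, so $\tilde\lambda(w)$
is hyperbolic by \eqref{trap}. The shape of $\Omega$ is fixed. By
Koebe's theorem, hyperbolic parameters fill a definite proportion of
arbitrarily small discs about $\lambda$, a contradiction.
\end{proof}

A \emph{stage} is a quadruple $(n,K,M,L)$ with $n,M\ge2$,
$1\le K\le M$ and
\[
|\re z_j|\le K,\quad|z_j|\le M\quad(j\le n),\qquad|D_n|\ge e^{K+L}.
\]
Its \emph{ratio} is $\Gamma=L/\log(nM)$. Its rectangle is
$Q=\{|\re z|\le K,\ |\im z|\le M\}$. In the next three lemmas we fix a
stage whose ratio exceeds a large constant.

\begin{lem}\label{close}
There are $1\le k\le n$ and $y$ with $0<|y-\lambda|\le e^{-K-L/3}$,
$y_k=\infty$, and $\dist(y_j,Q)\lesssim\log M$ for $j<k$.
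\end{lem}
\begin{proof}
By Cauchy's estimate, there is a least $k\le n$ such that $f^k$ does
not map $B(\lambda,e^{-K-L/2})$ into the open $1$-neighbourhood of
$Q$. Choose $x$ in this disc with $\dist(x_k,Q)=1$. The domain
$\cbar\setminus Q$ pulls back to $x$ by some $\psi$, and its
hyperbolic distance from $x_k$ to $\infty$ is $O(\log M)$. Put
$y=\psi(\infty)$. The bound on $y_j$ follows from \eqref{bloch}.
Since $z_k\in Q$, the map $\psi$ omits $\lambda$, and Koebe's theorem
gives $|y-\lambda|\le M^C|x-\lambda|$.
\end{proof}

Let $\sigma$ be the hyperbolic density of
$X=\ccc\setminus\{\pm y_0,\dots,\pm y_{k-1}\}$. Call the two discs
$B(\pm\lambda,e^{-K-L/6})$ the \emph{cores}. The only punctures in
them are $\pm y$. Comparison with $\ccc\setminus\{\pm y\}$ gives
\begin{equation}\label{cusp}
\sigma(z)\gtrsim\frac1{|z\mp y|\log(1/|z\mp y|)}\quad\text{near }\pm y.
\end{equation}

\begin{lem}\label{mane}
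If $x_l\in X$ and $x_1,\dots,x_l$ are outside the cores, then
\[
|D_l(x)|\,\sigma(x_l)\ge\tfrac12\exp(l/n^C)\,\sigma(x).
\]
\end{lem}
\begin{proof}
Take an odd $(1+\delta)$-quasiconformal map $h$, with
$\delta\lesssim e^{-L/12}$, which sends $y$ to $\lambda$ and is the
identity outside $B(\pm\lambda,e^{-K-L/4})$. Then $F=h^{-1}\circ f$ is
an odd universal covering of $\cbar\setminus\{\pm y\}$ with
$F(y_j)=y_{j+1}$. So $X'=F^{-1}(X)$ lies in $X$, and its hyperbolic
density satisfies $\sigma'\ge\sigma$.

A $(1+\delta)$-quasiconformal self-map $g$ of the unit disc fixing $0$
satisfies $|g(\zeta)|\le4^{\delta}|\zeta|^{1/(1+\delta)}$, see
\cite[II.3]{LV}. We apply this to lifts of $h^{\pm1}$. By
\eqref{cusp}, $h$ is the identity on a $\sigma$-ball of radius $c/M$
about any point outside the cores. So the hyperbolic density of $h(X)$
at such a point is at most $(1+C\delta\log M)\sigma$, and
\[
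|f'(x_j)|\,\sigma(x_{j+1})\ge(1-C\delta\log M)\,\sigma'(x_j).
\]
As $\Gamma$ is large, it suffices to find $C_2,C_3$ such that among
any $n^{C_2}$ consecutive times one has
$\sigma'(x_j)\ge(1+n^{-C_3})\sigma(x_j)$.

Call a Jordan curve $\tau\subset X$ \emph{tidy} if it is not
null-homotopic and either equals $-\tau$ or is disjoint from it. At
every point of $X$ there is a loop of length at most $R=C_1\log n$
freely homotopic to a tidy curve. Indeed, $X$ has area $O(n)$, so a
shortest nontrivial loop $\beta$ at the point has length $O(\log n)$,
and it is simple. If it meets $-\beta$, use a symmetric curve running
just inside the unbounded face of the graph $\beta\cup-\beta$.

We claim that no power of a tidy curve has $2n+2$ successive
$F$-lifts which are closed and nontrivial in $X$. If a power of $\tau$
has a closed lift, then $\tau$ bounds a disc $W$ omitting $\pm y$.
This disc lifts homeomorphically, so nontrivial lifts of $\tau$ are
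tidy. There are three types: $0\in W=-W$, or $\infty\in W=-W$, or
$W\cap-W=\emptyset$. A symmetric lift of $W$ contains $0$, so the
second and third types are followed by the third. Along a run of the
first type, or of the third, each disc is a lift of the previous one.
The largest index of a puncture $\pm y_j$ in the disc then decreases.
So these runs have length at most $n$, proving the claim.

Now suppose that $\sigma'(x_j)<(1+n^{-C_3})\sigma(x_j)$ for
$0\le j<n^{C_2}$. Lift the inclusion $X'\to X$ at $x_j$ to a self-map
of the unit disc fixing $0$. By the Schwarz--Pick lemma it differs
from a rotation by $O(e^Rn^{-C_3})$ on the hyperbolic ball of radius
$R+2$. By Rouch\'e's theorem, each $\gamma\in\pi_1(X,x_j)$ of length
at most $R+1$ is represented by a loop $\gamma'$ in $X'$ of almost the
same length there. If $C_3$ and then $\Gamma$ are large, the class
$F_*\gamma'\in\pi_1(X,x_{j+1})$ is longer than $\gamma$ by at most
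$n^{-2C_2}$. As $F_*$ is injective, nontrivial classes stay nontrivial
and non-commuting classes stay non-commuting.

Let $\nu_j$ be the largest number of nontrivial, pairwise
non-commuting classes at $x_j$ of length at most $R+jn^{-2C_2}$. Carry
such a family forward $2n+2$ steps. By the claim, no member is then a
power of the short tidy class at the new base point, so none commutes
with it. Hence $\nu_{j+2n+2}\ge\nu_j+1$.

On the other hand, the lengths of non-commuting classes satisfy
$\sinh(l_1/2)\sinh(l_2/2)\ge1$, by \cite[Theorem 8.3.1]{Bea}. If
$\nu_j\ge2$, every nontrivial class at $x_j$ therefore has length
$\gtrsim e^{-R/2}$. Packing balls in the universal cover gives
$\nu_j\lesssim e^{2R}=n^{2C_1}$. For large $C_2$ this is a
contradiction.
\end{proof}

In particular, if $z_j\in X$ and $K_{j-1}\le K+L/20$, then
\eqref{cusp} gives
\begin{equation}\label{grow}
|D_j|\,\sigma(z_j)\ge\exp(K+L/4+j/n^C).
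\end{equation}

\begin{lem}\label{koebe}
Suppose $K_{m-1}\le K+L/20$ and $\rho:=\dist(z_m,Q)\ge C\log M$. Then
$B(z_m,\rho/2)$ pulls back, and
$|D_m|\ge\ell(z_m)\exp(K+L/5+m/n^C)$.
\end{lem}
\begin{proof}
We have $\sigma(z_m)\lesssim M^C/\ell(z_m)$, so the inequality follows
from \eqref{grow}.

Consider any orbit with $x_m\in B(z_m,\rho/2)$ and
$|\re x_j|\le K+L/12$ for $j<m$. By \eqref{cusp}, the points
$x_1,\dots,x_m$ are at $\sigma$-distance $\gtrsim1/M$ from the cores.
For $r_0=c\rho/M$, the disc $B(x_m,r_0)$ has $\sigma$-radius $O(c/M)$.
By Lemma~\ref{mane} and induction, its successive preimages have at
most twice that radius. They miss the cores, so $B(x_m,r_0)$ pulls
back.

Suppose that $B(z_m,r)$ pulls back, with $r_0\le r\le\rho/2$. By
\eqref{bloch}, $|\psi_j(w)-z_j|\lesssim\log M$ for $j<m$ and
$|w-z_m|\le r-r_0/2$. The previous paragraph applies to all these
backward orbits, so $\psi$ extends to $B(z_m,r+r_0/2)$. Repeating
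this, we reach the radius $\rho/2$.
\end{proof}

\begin{lem}\label{slow}
Suppose $\lambda$ has stages of arbitrarily large ratio. Then for each
$R$ there is $\kappa>0$ such that
\begin{equation}\label{exp}
|D_l(x)|\ge\kappa e^{\kappa l}\quad\text{whenever }
x_0,\dots,x_{l-1}\in B(0,R).
\end{equation}
If $\lambda$ is also typical, then $|z_j|+\log j=o(s_j)$.
\end{lem}
\begin{proof}
A point within $\delta$ of a finite puncture of $X$ follows it to a
pole. If $\delta\le M^{-Cn}$, it reaches modulus at least
$M^{-Cn}/\delta$ within $n$ steps. Given $R$, choose a stage whose
cores miss $f(B(0,R))$. For a long orbit as in \eqref{exp}, the point
$x_{l-n-1}$ is at a definite distance from the punctures. Apply
Lemma~\ref{mane} up to that time. As $\sigma$ and $|f'|$ are bounded
below on $B(0,R)$, we obtain \eqref{exp}.

Now let $\lambda$ be typical. Fix $0<\theta<1/100$ and then a large
$b$. Given a stage, let $m>n$ be the first time with
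\[
|\re z_m|>K+\theta L\quad\text{or}\quad|z_m|>8M+\theta L .
\]
For $n<j<m$, the first remark gives $\sigma(z_{j-n-1})\le M^{Cn}L$.
Since $s_j\ge L$, \eqref{grow} implies
\begin{equation}\label{time}
\log j\lesssim\log(nM)+\log s_j\qquad(n\le j<m).
\end{equation}
If $m=\infty$ the orbit is bounded and we are done.

Otherwise let $\rho=\dist(z_m,Q)\ge\theta L$. For large $\Gamma$,
Lemma~\ref{koebe} gives $\eta_m\le e^{-L/10}$. A parameter satisfying
\eqref{near} has the stage $(n,K+V,M+V,L-2V)$, and $\Omega$ is at
distance at least $\rho/2$ from its rectangle. So Lemma~\ref{koebe}
also verifies the pullback hypothesis of Lemma~\ref{porous}. Hence
there is $\Gamma_0=\Gamma_0(\lambda,\theta,b)$ such that
$\log|D_m|\ge|\re z_m|+b\rho$ whenever $\Gamma\ge\Gamma_0$.

Define a new stage $(m,K',M',L')$ by
\[
K'=\max(K+\theta L,|\re z_m|),\qquad M'=8M+\rho,\qquad L'=\log|D_m|-K'.
\]
Either $K'=|\re z_m|$, or $\rho\ge6M+\theta L\ge K'$. In both cases
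$L'\ge(b-1)\rho\ge(b-1)\theta L$. Also $K'\le K+\rho$, so
Lemma~\ref{koebe} gives $m/n^C\le2L'$. For $b$ large in terms of
$\theta$, we conclude that
\[
L'\ge2L,\qquad\frac{M'}{L'}\le\frac M{2L}+\frac\theta4,\qquad
\frac1{\Gamma'}\le\frac1{2\Gamma}+\frac{C\log L'}{L'} .
\]
Starting from a stage of large enough ratio, we can therefore continue
indefinitely. The ratios tend to infinity, and eventually
$M\le\theta L$. Then $|z_j|\le9\theta s_j$ for $n\le j<m$, and
\eqref{time} gives $\log j=o(s_j)$. Finally let $\theta\to0$.
\end{proof}

\begin{lem}\label{third}
If $\lambda$ is typical and the ratios of its stages are bounded
above, then $s_N=O(\log^3N)$.
\end{lem}
\begin{proof}
Here constants depend on $\lambda$. By hypothesis,
$s_n\le K_n+C\log(nM_n)$. By Lemma~\ref{dist} and \eqref{trap},
$K_n\le s_n+\log n+C$. So with $\Lambda=C\log(NM_N)$ we have
$|s_n-K_n|\le\Lambda$ and $s_n\le s_{n-1}+\Lambda$ for $n\le N$.

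Let $n_i$ be the first time with $s_{n_i}\ge10i\Lambda$, and suppose
$n_{i+1}\le N$. Some $j\in(n_{i-1},n_i]$ has
$|\re z_j|\ge(10i-1)\Lambda$. By Lemma~\ref{dist}, $z_{j+1+l}$ is
within $1$ of $\pm z_l$ for $l\le n_{i-1}$. Thus
$K_{j+n_{i-1}}\le(10i+2)\Lambda$, and $n_{i+1}>2n_{i-1}$. It follows
that
\begin{equation}\label{quasi}
s_N\lesssim\log N\,\log(NM_N).
\end{equation}

It remains to show that $Y:=\log M_N$ is $O(\log^2N)$. Suppose that
$Y/\log^2N\to\infty$ along a sequence. Put $\mu_m=\max_{j<m}|z_j|$.
Call $m\le N$ a jump if $|z_m|\ge(1+1/N)\mu_m$ and
$|z_m|\ge e^{Y/2}$. At a jump, $B(z_m,|z_m|/2N)$ pulls back, so
$s_m\ge s_{m-1}+Y/3$ by \eqref{bloch}. By \eqref{quasi} there are
$O(\log N)$ jumps. The product of $|z_m|/\mu_m$ over all jumps is
$\gtrsim e^{Y/2}$. So some jump has $R:=|z_m|/\mu_m\ge e^{cY/\log N}$.

At this time the whole disc $\{|z|>\mu_m\}\cup\{\infty\}$ pulls back.
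By Koebe's theorem and \eqref{bloch}, the disc
$B(\lambda,cR|z_m|/|D_m|)$ is mapped into $B(z_j,C)$ for each $j<m$.
Now \eqref{trap} gives $|D_m|\gtrsim R|z_m|e^{K_{m-1}}$, whence
$\eta_m\lesssim N^{16}Y^2/R\to0$. Apply Lemma~\ref{porous} with $b=1$
and $\rho=|z_m|/2$. Its pullback hypothesis holds because the discs
concerned omit all earlier points $\pm\tilde z_j$. We obtain
$s_N\ge e^{Y/2}/2$, contradicting \eqref{quasi}.
\end{proof}

We turn to the statistical part. Let $N(s)$ be the first $n$ with
$s_n\ge s$. Fix a large constant $A$ and then a much smaller
$\varepsilon>0$. Let $\lambda_*$ satisfy both conclusions of
Lemma~\ref{slow}, and choose a large $C_0$ such that
\begin{equation}\label{good}
|z_j|+\log(j+1)\le\varepsilon s_j+C_0
\end{equation}
holds at $\lambda_*$ for all $j$. Take $R_0$ large in terms of
$A,\varepsilon,C_0$. By compactness, \eqref{exp} holds with $R=R_0$
and a fixed $\kappa$ on a neighbourhood of $\lambda_*$. Let $\G(s)$ be
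the set of parameters in this neighbourhood for which $N(s)<\infty$
and \eqref{good} holds for $j\le N(s)$. Put $\G=\bigcap_s\G(s)$. We
write $\lesssim_*$ when constants may depend on these choices. Other
constants do not.

Let $s$ be large, $\lambda\in\G(s)$ and $H=10\varepsilon s$. We ignore
the countably many prepoles $x$. A time $j\le e^H$ is
\emph{admissible} for $x$ if $|x_i|\le2H$ for all $i<j$. It is a
\emph{visit} if moreover $|x_j|\ge R_0$. Its \emph{size} $t_j$ and
its weighted derivative are
\[
t_j=\min(|x_j|,H),\qquad d_j=|D_j(x)|\,t_j^2/|x_j|^2 .
\]
Write $\Delta(r)=\{|z|>r\}\cup\{\infty\}$. A visit is \emph{free} if
$j=0$ or $\Delta(t_j/A)$ pulls back. By \eqref{bloch},
\begin{equation}\label{record}
\Delta(t_j/2)\text{ pulls back}\quad\Longrightarrow\quad
|D_i(x)|\le d_j/\sqrt{t_j}\quad(i<j).
\end{equation}
The next proof uses Przytycki's shrinking neighbourhoods \cite{Prz}.

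\begin{lem}\label{parent}
Every visit $j$ has a last free visit $i\le j$, its \emph{ancestor}.
We have $t_j\le t_i$, $j-i\lesssim N(8t_i)\log^2t_i$ and
\[
-Ct_i\le\log(d_j/d_i)\le C\log t_i\,\log(2t_i/t_j).
\]
\end{lem}
\begin{proof}
Suppose $j$ is not free. Let $i_*$ be the last free visit before $j$,
or $0$ if there is none. We find a visit $i\in[i_*,j)$ with
\begin{equation}\label{link}
t_i\ge2t_j,\qquad j-i\lesssim N(8t_i)\log t_i,\qquad
e^{-Ct_i}\le d_j/d_i\le t_i^4 .
\end{equation}
Iterating this proves the lemma.

Use the coordinate $\zeta=t_j/(Az)$ at time $j$, and let
$r_k=2+2/(k+1)$. Let $\phi_k$ be the branch of $f^{-k}$ along the
orbit, on $|\zeta|<r_k$. If $\phi_k$ omits $\pm\lambda$ on
$|\zeta|<r_{k+1}$, then $\phi_{k+1}$ exists. So either $\{|\zeta|<2\}$
pulls back to time $i_*$, or some $\phi_k$ with $k<j-i_*$ takes a
value $\pm\lambda$ in $\{|\zeta|<r_{k+1}\}$.

In the second case $z_k\in\Delta(t_j/4A)$. Applying \eqref{bloch} at
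the point sent to $\pm\lambda$, and then Koebe's distortion theorem,
we get $\dist(x_{j-k},\pm\lambda)\lesssim k^Ce^{-s_{k-1}}$. With
$i_1=j-k-1$, this means that
\[
|x_{i_1}|\ge s_{k-1}-C\log k-C .
\]
If $k>N(s)$, the right side exceeds $2H$, which is impossible. So
\eqref{good} applies to $k$. It gives
$\varepsilon s_k\ge t_j/8A\ge C_0$ and
$|z_k|+\log k\le2\varepsilon s_k$. As
$s_k\le s_{k-1}+2\log|z_k|+C$, we deduce
\[
|x_{i_1}|\ge s_k/2\ge4t_j,\qquad k\le N(4|x_{i_1}|),\qquad
|dx_{i_1}/d\zeta|\lesssim e^{|x_{i_1}|}.
\]

Repeat the argument at time $i_1$ with the coordinate $z-x_{i_1}$, and
so on. We get visits $i_1>\dots>i_l\ge i_*$, possibly with $l=0$,
whose moduli increase by factors of at least $4$. The last coordinate
disc of radius $2$ pulls back to time $i_*$. In the original
coordinate, put
\[
\delta_\nu=|dx_{i_\nu}/d\zeta|=At_j|D_{i_\nu}(x)|/d_j
\le e^{C|x_{i_\nu}|}.
\]
If $\delta_\nu>1/|x_{i_\nu}|$ for some $\nu$, then $i=i_\nu$ satisfies
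\eqref{link}.

Otherwise $\sum\delta_\nu\le2/R_0$. By induction on $\nu$, the disc
$\{|\zeta|<1\}$ then pulls back to time $i_\nu$ with distortion at
most $C\prod_{\mu\le\nu}(1+C\delta_\mu)$. Indeed, its image at time
$i_\nu+1$ has diameter
$O(\delta_\nu)\dist(x_{i_\nu+1},\pm\lambda)$. So the next inverse
branch of $f$ exists and has distortion $1+O(\delta_\nu)$. The
resulting set has diameter $O(\delta_\nu)$ and lies at the centre of
the next coordinate disc, so the following block of branches also has
distortion $1+O(\delta_\nu)$. At time $i_*$ we obtain a set of bounded
diameter. If $i_*>0$, it lies in $\Delta(t_{i_*}/A)$, which pulls
back. Thus $j$ is free, a contradiction.
\end{proof}

Free visits $i\ge1$ have $d_i\ge1$, by \eqref{record}. So
Lemma~\ref{parent} and \eqref{exp} give
\begin{equation}\label{lower}
|D_j(x)|\ge e^{-CH}\quad\text{for admissible }j .
\end{equation}
Put $W(t)=N(8t)\log^2t+t$. If $i$ is a free visit and $m>i$ is
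admissible, then
\begin{equation}\label{length}
m-i\lesssim_*\sum_{\text{free }l\in[i,m)}W(t_l)
+\max_{l<m}\log|D_l(x)| .
\end{equation}
To see this, let $l$ be free and let $l'$ be the next free visit, or
$m$. The last visit $j<l'$ has $j-l\lesssim W(t_l)$ and
$|D_{j+1}(x)|\ge e^{-Ct_l}d_l$. By \eqref{exp},
$l'-j\lesssim_*t_l+\log^+(|D_{l'-1}(x)|/d_l)$. These logarithms
telescope, by \eqref{record}.

Let $S_a(x)=\sum t_j^{3/2}$, summed over the free visits $j\ge1$ with
$a\le\log d_j\le s$ and $\max_{i<j}|x_i|\le H$.

\begin{lem}\label{moment}
The mean of $S_a$ over a disc $U$ is $\lesssim_*s$ in both of the
following cases:
\begin{itemize}
\item[(i)] $a=s/20$ and the radius of $U$ is at least $e^{-s/40}$;
\item[(ii)] $a=0$ and $U=B(0,1)$.
\end{itemize}
\end{lem}
\begin{proof}
For $k\le3\log s+1$ let $a_k=a-Ck\log^2H$. Let $U_k$ be the
neighbourhood of $U$ of radius $ke^{-s/30}$ in case (i), and of radius
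$Ck$ in case (ii). Let $I_k$ be the integral over $U_k$ of the sum
defining $S_{a_k}$, but allowing earlier moduli up to $H+Ck$. By
\eqref{record} the sum has at most $s$ terms. So
$I_k\le H^{3/2}s\area(U_k)$, and visits of size less than $AR_0$
contribute $\lesssim_*s\area(U_k)$.

Consider the visits counted in $I_k$ with size in $[T,2T)$, where
$T=2^lAR_0$, and let $T'=4T/A$. Each determines a branch $\psi$ of
$f^{-j}$ on $\Delta(T'/2)$. By Koebe's theorem,
\[
\area\psi(\Delta(T))\lesssim A^{-2}\area\psi(\{T'\le|z|<2T'\}).
\]
For fixed $j$, distinct branches have disjoint images. A point of the
set on the right has a visit at time $j$, of size in $[T',2T')$, to
which \eqref{record} applies. Its value of $d_j$ is $\asymp A^{-2}$
times the original one. By \eqref{bloch} and Koebe's theorem, the
point lies in $U_{k+1}$ and its earlier moduli are at most $H+C(k+1)$.
By Lemma~\ref{parent} and \eqref{record}, the ancestor of this visit
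is either $0$ or is counted in $I_{k+1}$. It can be $0$ only in case
(ii), and then its size is $O(k+1)$.

Successive visits of this kind multiply $d_j$ by at least
$\sqrt{T'}$. By Lemma~\ref{parent}, an ancestor of size $t\ge T'$
therefore accounts for $O(\log^2(2t/T'))$ of them. Its total
contribution, over all $T$, is at most
\[
C\sum_{T:\,T'\le t}T^{3/2}A^{-2}\log^2(2t/T')\le CA^{-1/2}t^{3/2},
\]
with $C$ independent of $A$. For large $A$ we obtain
\[
I_k-\tfrac12I_{k+1}\lesssim_*s\area(U_{k+1}).
\]
Iterate this about $3\log s$ times, and use the trivial bound for the
last $I_k$. Since $\area(U_k)\lesssim(k+1)^2\area(U)$, the lemma
follows.
\end{proof}

Set $\Theta(s)=1+\sup_{1\le t\le s}N(t)/t^{3/2}$.

\begin{lem}\label{exclude}
Let $s$ be large, let $E\subset\G(1.2s)$, and let $E^+$ be the
$e^{-1.01s}$-neighbourhood of $E$. Outside a set of area
$\lesssim_*s^{-1/10}\area(E^+)$, every $\lambda\in E$ lies in
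$\G(1.45s)$ and satisfies
\[
N(1.45s)-N(1.15s)\le s^{6/5}\,\Theta(s^{4/5}).
\]
\end{lem}
\begin{proof}
Cover $E$ with bounded overlap by discs $B(\lambda_0,e^{-1.01s})$,
$\lambda_0\in E$. Fix one of them, and let $n$ be $N(s)$ for
$\lambda_0$. By \eqref{good}, \eqref{lower} and Lemma~\ref{dist}, on
$B(\lambda_0,e^{-s-C\varepsilon s})$ the point $z_n$ moves by at most
$1$, and each $D_j$, $j\le n$, changes by a factor of at most $2$.
Lemma~\ref{trans} gives $|u_n(\lambda_0)|\ge e^{s-C\varepsilon s}$. By
Cauchy's estimates, $\lambda\mapsto z_n(\lambda)$ maps our disc
injectively, with bounded distortion, onto a definite proportion of a
disc $U$ of radius at least $e^{-s/40}$.

Apply Lemma~\ref{moment}(i) to $f_{\lambda_0}$. After discarding a
proportion $\lesssim_*s^{-1/10}$ of our disc, we may assume that
$x=z_n(\lambda)$ has $S_{s/20}(x)\le s^{11/10}$. Fix such a
$\lambda\in E$. From now on $z_j,s_j,N,\Theta$ refer to $\lambda$,
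while $x$ is iterated by $f_{\lambda_0}$.

Let $m$ be the first time at which $\log|D_m(x)|\ge s/2$, or
$|x_m|>H$, or $m=\lfloor e^H\rfloor$. By \eqref{lower} and
Lemma~\ref{dist}, for $j<m$ we have
\[
|z_{n+j}-x_j|\le e^{-s/3},\qquad
s_{n+j}=s+\max_{i\le j}\log|D_i(x)|+O(\log s).
\]
Also, $|x_m|>H$ implies $|z_{n+m}|>H/2$. Since $\lambda\in\G(1.2s)$,
it follows that $n+m>N(1.2s)$. So the first time $m_0$ with
$\log|D_{m_0}(x)|\ge s/10$ satisfies $m_0<m$ and $n+m_0\le N(1.15s)$.

Every visit in $[m_0,m]$ has its ancestor counted in $S_{s/20}(x)$.
For ancestors in $[m_0,m]$ this follows from \eqref{record}. An
earlier ancestor is also the ancestor of the first visit $j\ge m_0$.
By \eqref{exp} we have $d_j\gtrsim_*e^{s/10}$, so Lemma~\ref{parent}
applies. Hence all visits in $[m_0,m]$ have size at most $s^{11/15}$.
The value $N(8t)$ for $\lambda_0$ is at most $N(8t+1)$ for $\lambda$.
So \eqref{exp} and \eqref{length} give
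\[
m-m_0\lesssim_*s^{11/10}\log^2s\;\Theta(s^{4/5}).
\]
By \eqref{good}, this implies $n+m\le e^{1.17\varepsilon s}$. Thus we
stopped because $\log|D_m(x)|\ge s/2$, and $N(1.45s)<n+m$. The
required inequality follows. For $N(1.2s)<j<n+m$ we have
$|z_j|+\log(j+1)\le1.2\varepsilon s\le\varepsilon s_j$, so
$\lambda\in\G(1.45s)$.
\end{proof}

\begin{lem}\label{acip}
Almost every $\lambda\in\G$ satisfies {\rm(b)}.
\end{lem}
\begin{proof}
Here constants depend on $\lambda$. Apply Lemma~\ref{exclude} with
$s=1.2^l$, and the Borel--Cantelli lemma. For almost every
$\lambda\in\G$ we get $N(s)\lesssim s^{6/5}\Theta(s^{4/5})$. Then
$N(s)/s^{3/2}\le\Theta(s)/2$ for large $s$, so $\Theta$ is bounded and
$N(s)\lesssim s^{6/5}$. This is the growth claimed in (b), and it
gives $W(t)\lesssim t^{3/2}$.

A meromorphic map with finitely many singular values has no wandering
or Baker domains \cite{Ber}. Non-repelling cycles and rotation domains
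are excluded by \eqref{exp}, which holds for every $R$: the growth
just proved and \eqref{good} provide stages of arbitrarily large
ratio. So the Julia set is $\cbar$.

Let $s$ be large. By Lemma~\ref{moment}(ii), $S_0(x)\lesssim s$ on
half of $B(0,1)$. For such $x$, define $m$ as in the previous proof.
All visits up to time $m$ have size $O(s^{2/3})$, and $m\lesssim s$ by
\eqref{exp} and \eqref{length}. Hence $\log|D_m(x)|\ge s/2$.

Put $\Phi_j=\sum_{i\le j}|D_i(x)|$. The increments
$\log(\Phi_j/\Phi_{j-1})$, $j\le m$, sum to at least $s/2$, and each
is $O(\log(2+|x_j|))$. By Lemma~\ref{parent}, the visits $j$ with a
given ancestor $i$ together contribute at most
\[
C\log t_i+\log\Big(\sum_j d_j/d_i\Big)\lesssim\log^2t_i .
\]
So for a large fixed $T$, the times with $|x_j|>T$ contribute at most
$s/4$. There are therefore $\gtrsim s$ times $j\le m$ with
$|x_j|\le T$ and $\Phi_j\lesssim|D_j(x)|$. At these times, by
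Lemma~\ref{dist}, a disc of fixed radius about $x_j$ pulls back into
$B(0,2)$ with bounded distortion.

Let $\mathcal Lg(w)=\sum_{f(z)=w}g(z)|f'(z)|^{-2}$, and let $g$ be the
indicator of $B(0,2)$. We have shown that
$\sum_{j\le Cs}\mathcal L^jg\gtrsim s$ on one of a fixed finite list
of small discs. Each of these contains an iterated preimage of $0$.
So the same bound holds on a fixed neighbourhood of $0$, for all large
$s$. Put $h=\liminf\frac1n\sum_{j<n}\mathcal L^jg$. By Fatou's lemma,
$h$ is integrable and $\mathcal Lh\le h$. As $\mathcal L$ preserves
integrals, $h$ is an invariant density. It is positive near $0$, and
the images of that neighbourhood cover almost all of $\ccc$. So $h>0$
almost everywhere.

A set of positive area consists of points $x$ having infinitely many
of the above times $j$, and the pullbacks shrink to $x$. Any
completely invariant set, or its complement, has such an $x$ as a
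density point. It then has full measure in some disc, and so in
$\ccc$. This proves ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The alternatives are mutually exclusive, and almost every
non-hyperbolic parameter is typical. If the ratios of its stages are
bounded above, Lemma~\ref{third} gives (c). Otherwise
Lemma~\ref{slow} applies. For each integer $C_0$, the parameters of
this kind which satisfy \eqref{good} for all $j$ are covered by
countably many of the sets $\G$. By Lemma~\ref{acip}, almost all of
them satisfy (b).
\end{proof}

To see that (b) has positive area, take $\lambda_*=2\pi i$. Then
$z_1=0$ is a repelling fixed point and $|D_n|=\pi^n$, so both
conclusions of Lemma~\ref{slow} hold. The function $z_1(\lambda)$ has
a simple zero at $\lambda_*$. By linearization at $0$, the map $z_n$
sends $B=B(\lambda_*,c\pi^{-n})$ with bounded distortion onto a
definite proportion of $B(0,1)$. On $B$, the points $z_j$ are bounded
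and $|D_j|\asymp\pi^j$ for $j\le n$.

Let $s=n\log\pi$. By Lemma~\ref{moment}(ii) for $f_{\lambda_*}$, we
have $S_0(z_n(\lambda))\le s^{11/10}$ outside a proportion
$\lesssim_*s^{-1/10}$ of $B$. For these $\lambda$, stop the orbit of
$z_n(\lambda)$ as in Lemma~\ref{exclude}. Its visits have size at most
$s^{11/15}$, and its length is at most $s^2$ by \eqref{exp} and
\eqref{length}. Lemma~\ref{dist} and \eqref{lower} then show that
$\lambda\in\G(1.45s)$. Now apply Lemma~\ref{exclude} successively at
$1.2s,\,1.2^2s,\dots$. The total proportion of $B$ removed is
$\lesssim_*s^{-1/10}$. For large $n$, therefore, $\G\cap B$ has
positive area, and Lemma~\ref{acip} applies.

\end{document}
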